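\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\SSS}{\mathcal S}
\newcommand{\UUU}{{\bf U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\note}{\medskip\noindent{\bf Note.}\ }
\newcommand{\notes}{\medskip\noindent{\bf Notes.}\ }
\newcommand{\proof}{\noindent{\it Proof.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

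\begin{document}

\title{Cluster structures on complex simple Poisson-Lie groups:
the Gekhtman--Shapiro--Vainshtein conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simply connected complex simple algebraic group.
Gekhtman, Shapiro and Vainshtein conjectured that every Belavin--Drinfeld
triple gives a cluster structure on $G$ compatible with the corresponding
Sklyanin brackets. We decide this conjecture for every $G$ and every triple.
The triple defines a partial bijection of the simple roots. The conjecture
is true if this bijection has no cycles, and false otherwise.
The same alternative holds for the brackets given by pairs of triples.
\end{abstract}

Let $G$ be a simply connected complex simple algebraic group, and let
$\g$ be its Lie algebra. The factorizable Poisson-Lie structures on $G$ fall
into classes indexed by Belavin--Drinfeld triples $\Gamma$ \cite{BD}. A triple
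determines a torus $H_\Gamma\subset G$. Gekhtman, Shapiro and Vainshtein
conjectured \cite[Conjecture 3.2]{GSV12} that for each $\Gamma$ there is a
cluster structure on $G$ with the following properties:
\begin{itemize}
\item[(i)] it has $2\dim H_\Gamma$ frozen variables, and its exchange matrix
has full rank;
\item[(ii)] its cluster variables are regular, and its upper cluster algebra
is $\OO(G)$;
\item[(iii)] its global toric action is the two-sided action of
$H_\Gamma\times H_\Gamma$;
\item[(iv)] it is compatible with all Sklyanin brackets of the class $\Gamma$;
\item[(v)] up to scalars, it is compatible with no other Sklyanin bracket.
\end{itemize}

We determine exactly when this is so. A triple, or more generally a pair of
triples, defines a partial bijection $\tau$ of the simple roots. Let $\UUU$ be
the union of its cycles. If $\UUU=\emptyset$, the conjecture holds (Theorem
\ref{yes}). If $\UUU\ne\emptyset$, then (ii), (iii) and (iv) cannot hold
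together (Theorem \ref{no}).

The method comes from Karolinsky's classification of Lagrangian subalgebras of
$\g\times\g$ \cite{Ka}. There such a subalgebra is viewed as a partial
isomorphism between two Levi subalgebras, and this isomorphism is iterated. The
roots that never leave its domain span a smaller Levi subalgebra, in which a
twisted conjugacy class remains. We apply this idea to the composite of two
partial isomorphisms, and $\UUU$ plays the role of Karolinsky's stable set.
If it is empty, the iteration shows that a double Bruhat cell embeds in $G$, and
the cluster structure can be read off from the boundary of a torus in this cell.
If it is not empty, there are Casimir functions that no cluster structure can
accommodate.

The conjecture was proved for the trivial triple and for $SL_n$, $n\le4$, in
\cite{GSV12} (see also \cite{QY} for property (ii) in the trivial case), for
$SL_5$ in \cite{Ei}, and for the Cremmer--Gervais triple in \cite{GSV17}. The
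condition $\UUU=\emptyset$ is the {\it aperiodicity} of \cite{GSV24}, where
oriented aperiodic pairs for $SL_n$ are treated. The closest earlier work is
\cite{GSV23}. It constructs, for every $G$, a rational Poisson map from a
standard bracket to a Belavin--Drinfeld one, and it settles all aperiodic pairs
in type $A$. Our map $\Phi$ is a variant of that map. For a periodic triple in
$SL_6$, a {\it generalized} cluster structure was found in \cite{GSV22}, which
suggested that the conjecture needs modification. To our knowledge, Theorem
\ref{yes} is new for nontrivial triples outside type $A$, and the nonexistence
statement of Theorem \ref{no} is new in all types. We do not construct
generalized cluster structures in the periodic case.

Section \ref{poisson} describes the brackets, and Section \ref{main} states the
theorems. Section \ref{tori} attaches a seed to an open log-canonical torus, and
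Section \ref{embed} produces such a torus in $G$. Section \ref{cosets} deals
with double cosets in $G\times G$. The two theorems are proved in Sections
\ref{pfyes} and \ref{pfno}.

\section{Poisson structures on $G$}\label{poisson}

Fix a maximal torus $T$ and opposite Borel subgroups $B_\pm=TN_\pm$. Let $\Pi$ be
the set of simple roots and $w_0$ the longest element of the Weyl group, with a
representative $\dot w_0$. Put $\alpha^*=-w_0\alpha$. For $J\subset\Pi$, let
$P^\pm_J\supset B_\pm$ be the parabolic subgroups with Levi factor $M_J$. We
identify $\g^*$ with $\g$ by the Killing form and give $\g\times\g$ the form
$\langle a,a_1\rangle-\langle b,b_1\rangle$.

A {\it Belavin--Drinfeld triple} $\Gamma=(\Gamma_1,\Gamma_2,\gamma)$ is an isometry
$\gamma:\Gamma_1\to\Gamma_2$ between subsets of $\Pi$ that maps no nonempty set
into itself. It gives an isomorphism $\theta:e_{\pm\alpha}\mapsto
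e_{\pm\gamma\alpha}$ between the semisimple parts of the two Levi subalgebras.
With a bar denoting the projections to these parts, put
$$
\fq=\{(a,b)\in\mathfrak p^+_{\Gamma_1}\times\mathfrak p^-_{\Gamma_2}\mid
\theta(\bar a)=\bar b\},\qquad
\h_\Gamma=\{x\in\ft\mid\alpha(x)=(\gamma\alpha)(x),\ \alpha\in\Gamma_1\}.
$$
The subalgebra $\fq^\perp\subset\fq$ consists of the pairs whose Levi components
have no central part. Let $Q$, $Q^0$ and $H_\Gamma$ be the connected algebraic
groups with Lie algebras $\fq$, $\fq^\perp$ and $\h_\Gamma$. The quotient
$Q/Q^0$ is a torus, and all characters of $Q$ are trivial on $Q^0$.

By \cite{BD}, the $r$-matrices of the class $\Gamma$ correspond to the Lagrangian
subalgebras $\fl$ with $\fq^\perp\subset\fl\subset\fq$ and
$\fl\cap\g_{diag}=0$. Every $\xi\in\g$ is uniquely $a-b$ with $(a,b)\in\fl$, and
the $r$-matrix is the map $\xi\mapsto a$. Two $r$-matrices of the class differ by
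an element of $\wedge^2\h_\Gamma$. We have
$$
\fq=\fl\oplus(\h_\Gamma)_{diag},\qquad \fl=\fl_-\oplus\Lambda\oplus\fl_+,
$$
where $\fl_\pm=\fl\cap(\fn_\pm\times\fn_\pm)$ and $\Lambda=\fl\cap(\ft\times\ft)$.

Take a second triple $\Gamma'$ and a subalgebra $\fl'$ of its class. Primes will
mark the objects attached to them. We write a covector at $X\in G$ as
$v\mapsto\langle\xi,vX^{-1}\rangle$ with $\xi\in\g$. The Poisson structure $\pi$
given by $\fl$ and $\fl'$ is
\begin{equation}\label{pi}
\pi^\sharp\xi=aX-Xa'=bX-Xb',\qquad \xi=a-b=\Ad_X(a'-b'),
\end{equation}
where $(a,b)\in\fl$ and $(a',b')\in\fl'$. For $\fl=\fl'$ it is the Sklyanin
bracket, up to sign. Let $\pi_0$ be the structure obtained from (\ref{pi}) with
$\Lambda\oplus(\fn_+\times\fn_-)$ and $\Lambda'\oplus(\fn_+\times\fn_-)$ in place
of $\fl$ and $\fl'$. It differs from the standard structure by an element of
$\wedge^2(\ft\oplus\ft)$.

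The torus $H=H_\Gamma\times H_{\Gamma'}$ acts on $G$ by $X\mapsto tXt'^{-1}$,
with finite kernel. We regard its Lie algebra $\h$ as a space of vector fields.
It is the identity component of $\tilde H=(Q\cap G_{diag})\times(Q'\cap G_{diag})$.

\begin{lemma}\label{stab}
If $(g,g)\in Q$, then $g\in T$ and $\alpha(g)=(\gamma\alpha)(g)$ for
$\alpha\in\Gamma_1$. In particular, $\tilde H$ preserves $\pi$.
\end{lemma}

\proof Let $J\subset\Gamma_1$ be minimal with $g\in P_J^+$. The image of $g$ in
$M_{\Gamma_2}$ lies in $P^+_{J\cap\Gamma_2}$. By the definition of $\fq$, the
smallest standard parabolic subgroup containing this image has type $\gamma J$.
So $\gamma J\subset J$, whence $J=\emptyset$ and $g\in B_+$. Likewise $g\in B_-$.
The condition on the roots now follows from the definition of $\fq$. \qed

\section{Main theorems}\label{main}

A {\it seed} consists of generators $x_1,\dots,x_N$ of the field $\CC(G)$, where
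$N=\dim G$, divided into mutable and frozen ones, and of a vector
$b_k=(b_{jk})_j\in\mathbb Z^N$ for each mutable $k$. The square submatrix on the
mutable indices must be skew-symmetrizable. The exchange relations are
$x_kx'_k=x^{[b_k]_+}+x^{[-b_k]_+}$, and we put $y_k=x^{b_k}$. The {\it graph} of
the seed joins mutable indices $j,k$ when $b_{jk}\ne0$.

The {\it upper cluster algebra} consists of the functions that are Laurent
polynomials in every seed mutation equivalent to the given one, with nonnegative
powers of the frozen variables. The {\it global toric action} is the identity
component of the group of rescalings of the $x_j$ that fix all $y_k$. A Poisson
structure is {\it compatible} if all these seeds are log-canonical, that is,
$\{x_i,x_j\}=\Omega(e_i,e_j)x_ix_j$ for a constant skew form $\Omega$. This
implies
\begin{equation}\label{comp}
\Omega(e_j,b_k)=d_k\delta_{jk}\quad\mbox{for some }d_k\in\CC .
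\end{equation}
Conversely, for a log-canonical seed of full rank, (\ref{comp}) implies
compatibility \cite[\S4.1]{book}.

Define a partial bijection of $\Pi$ by
$$
\tau(\alpha)=\bigl(\gamma'^{-1}((\gamma\alpha)^*)\bigr)^*,
$$
whenever the right side makes sense. Let $\UUU$ be the set of simple roots on
which all powers of $\tau$ are defined.

\begin{theorem}\label{yes}
Suppose that $\UUU=\emptyset$. Then $G$ has a cluster structure with the following
properties.

{\rm 1)} It has $\dim H$ frozen variables, an exchange matrix of full rank and a
connected graph.

{\rm 2)} Its upper cluster algebra is $\OO(G)$. In particular, all cluster
variables are regular.

{\rm 3)} Its global toric action is the action of $H$.

{\rm 4)} It is compatible with $\pi$ for every choice of $\fl$ and $\fl'$.

{\rm 5)} The compatible Poisson structures are exactly $c\pi+s$ with $c\in\CC$ and
$s\in\wedge^2\h$. If $\fl=\fl'$, the Poisson-Lie structures among them are those
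with $s=\rho^R-\rho^L$, $\rho\in\wedge^2\h_\Gamma$.
\end{theorem}

\begin{theorem}\label{no}
Suppose that $\UUU\ne\emptyset$, and fix any $\fl$ and $\fl'$. Then there is no
cluster structure compatible with $\pi$ whose upper cluster algebra is $\OO(G)$
and whose cluster variables are $H$-homogeneous.
\end{theorem}

\begin{corollary}
The conjecture holds for $\Gamma$ if and only if there is no nonempty
$S\subset\Gamma_1$ with $S^*=S$ and $(\gamma S)^*=\gamma S$.
\end{corollary}

Indeed, let $\Gamma'=\Gamma$. Such a set $S$ lies in $\UUU$, and if
$\UUU\ne\emptyset$ one can take $S=\UUU\cup\UUU^*$.

\notes 1) In types $B_n$, $C_n$, $D_{2m}$, $E_7$, $E_8$ and $F_4$ we have
$\alpha^*=\alpha$. So the conjecture fails there for every nontrivial triple.
In type $A$ it first fails for $SL_6$, with $\Gamma_1=\{\alpha_1,\alpha_5\}$ and
$\Gamma_2=\{\alpha_2,\alpha_4\}$. In types $D_{2m+1}$ and $E_6$ it holds, for
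example, whenever $\Gamma_1\cap\Gamma_1^*=\emptyset$.

2) The Poisson-Lie structures with $c\neq0$ in part 5) are the multiples of
brackets of the class $\Gamma$. Those with $c=0$ come from $\wedge^2\h_\Gamma$
and are not factorizable. Any cluster structure satisfying (iii) is compatible
with them, so (v) is to be understood as a statement about the remaining
brackets.

\section{Seeds attached to open tori}\label{tori}

Gross, Hacking and Keel described cluster varieties as blow-ups of toric varieties
\cite{GHK}. In \cite{GLS}, cluster variables arise as the equations of the
hypersurfaces bounding an open torus. The next proposition shows that a Poisson
structure forces this picture. A divisor is called {\it Poisson} if all
Hamiltonian vector fields are tangent to it.

\begin{proposition}\label{seed}
Let $Z$ be a smooth affine Poisson variety such that $\OO(Z)$ is factorial and has
only constant units. Let a torus $H$ act on $Z$, and let $\TT\subset Z$ be an
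$H$-stable open subset isomorphic to $(\CC^*)^N$. Suppose that the coordinates of
$\TT$ are log-canonical, and that the Hamiltonian fields and $\h$ together span
the tangent spaces of $\TT$.

Then suitably scaled equations $x_j$ of the irreducible components $D_j$ of
$Z\setminus\TT$ form a seed of full rank, whose upper cluster algebra is
$\OO(Z)$. This seed satisfies {\rm(\ref{comp})} with all $d_k\ne0$. The $y_k$ are
$H$-invariant, and the frozen $D_j$ are Poisson divisors.
\end{proposition}

\proof The complement of $\TT$ is a divisor, and its equations $x_j$ form a basis
of $\OO(\TT)^\times/\CC^*$. So there are $N$ of them, and they are log-canonical
$H$-homogeneous coordinates on $\TT$. Let $\mathcal Y\subset\mathbb Z^N$ be the
lattice of exponents of $H$-invariant monomials. The spanning assumption says that
\begin{equation}\label{inj}
\mbox{the map }b\mapsto\Omega(\cdot\,,b)\mbox{ is injective on }\mathcal Y\otimes\CC .
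\end{equation}

{\it Step 1: two kinds of divisors.} Put $\omega=\bigwedge_j d\log x_j$. It has at
most simple poles. The wedge product of a power of $\pi$ with suitable elements of
$\h$ is a regular $N$-vector field on $Z$, equal to a nonzero constant multiple of
$\omega^{-1}$. So $\omega$ has no zeros. Call $k$ frozen if $\ord_{D_k}\omega=-1$,
and mutable if $\ord_{D_k}\omega=0$.

Let $\TT_k$ be the torus with coordinates $x_j$, $j\ne k$. Let $Z_k$ be the closure
of the image of $D_k$ in it. The residue of $\omega$ along $D_k$ is the pullback of
the invariant volume form of $\TT_k$. Hence $k$ is frozen if and only if
$Z_k=\TT_k$. In that case $\ord_{D_k}$ of a Laurent polynomial is the lowest power
of $x_k$ occurring in it. The field $\{\log x_k,\cdot\}$ does not lower this
valuation, so $D_k$ is Poisson.

{\it Step 2: a mutable divisor comes from one blow-up.} Let $k$ be mutable. The
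Jacobian of $(x_1,\dots,x_N)$ vanishes to order one along $D_k$. The corank of
the Jacobi matrix along $D_k$ is at least the codimension of $Z_k$ in $\TT_k$.
So $Z_k$ is a hypersurface, given by an irreducible Laurent polynomial $P$. The
function $z=P/x_k$ is regular at the generic point of $D_k$.

Consider the variety $\{x_kz=P\}\subset\TT_k\times\CC^2$. Over the smooth locus of
$Z_k$ it is smooth, and $\omega$ is a volume form on it there. Therefore the
birational map from $Z$ to this variety is \'etale at the generic point of $D_k$.
It identifies $\ord_{D_k}$ with the valuation of the divisor $x_k=P=0$. Thus, for
$f_i\in\OO(\TT_k)$,
\begin{equation}\label{val}
\ord_{D_k}\Bigl(\sum_i f_ix_k^i\Bigr)=\min_i\,(i+\ord_Pf_i).
\end{equation}

{\it Step 3: $P$ is a binomial.} For $j\ne k$, the function
$$\{x_j,P\}=x_k\bigl(\{x_j,z\}+\Omega(e_j,e_k)x_jz\bigr)$$
vanishes on $D_k$. So $P$ divides $\{\log x_j,P\}$. The latter involves only
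monomials occurring in $P$, hence it is a constant multiple of $P$. Also $P$ is
$H$-homogeneous, since $Z_k$ is $H$-stable.

It follows that a difference $b$ of two exponents of $P$ lies in $\mathcal Y$ and
satisfies $\Omega(e_j,b)=0$ for $j\ne k$. By (\ref{inj}), such vectors form a
lattice of rank at most one. Since $P$ is irreducible, it equals $1+c_kx^{b_k}$ up
to a unit. Here $c_k\neq0$, $b_k\in\mathcal Y$, $b_{kk}=0$, and (\ref{comp}) holds
with $d_k\ne0$. In particular, the $b_k$ are linearly independent, so we can
rescale the $x_j$ to make all $c_k=1$.

Skew-symmetry of $\Omega(b_j,b_k)$ gives $d_jb_{jk}=-d_kb_{kj}$. Choose the signs of
the $b_k$ so that $\arg d_k\in[0,\pi)$. Then the ratios $d_j/d_k$ are positive
rational numbers on each component of the graph. So the matrix is
skew-symmetrizable, and we have a seed.

{\it Step 4: the upper cluster algebra.} By (\ref{val}), a function on $\TT$ is
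regular along a mutable $D_k$ if and only if it is a Laurent polynomial in the
seed mutated at $k$. The rank is full. So by \cite[Corollary 1.9]{BFZ}, regularity
along all mutable divisors is equivalent to being a Laurent polynomial in every
seed.

Now let $j$ be frozen. No exchange binomial is divisible by $x_j$. By induction on
the number of mutations, $\ord_{D_j}$ is the lowest power of $x_j$ in every seed.
Hence the upper cluster algebra consists of the functions on $\TT$ that are regular
along all $D_j$. This is $\OO(Z)$. \qed

\section{An open Poisson embedding}\label{embed}

Let $C=B_+w_0B_+\cap B_-w_0B_-$ be the open double Bruhat cell. Let $L_-$ and $L'_+$
be the unipotent groups with Lie algebras $\fl_-$ and $\fl'_+$. Thus
$(n,m)\in N_-\times N_-$ lies in $L_-$ when $n\in M_{\Gamma_1}$ and the projection
of $m$ to $M_{\Gamma_2}$ is $\theta(n)$.

The map $L_-\to N_-$, $(n,m)\mapsto n^{-1}m$, is an isomorphism of varieties. Indeed,
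it is an orbit map with trivial stabilizer, the dimensions agree, and orbits of
unipotent groups in affine varieties are closed. The same holds for
$L'_+\to N_+$, $(m',n')\mapsto n'^{-1}m'$.

For $U\in C$, define $u\in N_-$ and $u'\in N_+$ by
$$U\in u\dot w_0B_-,\qquad U^{-1}\in u'\dot w_0B_+ .$$
Write $u=n^{-1}m$ and $u'=n'^{-1}m'$ as above, and put
$$\Phi(U)=n\,U\,n'^{-1}.$$
The morphism $\Phi:C\to G$ is $\tilde H$-equivariant by Lemma \ref{stab}.

\begin{proposition}[{\rm cf. \cite{GSV23}}]\label{poissonmap}
The map $\Phi:(C,\pi_0)\to(G,\pi)$ is Poisson.
\end{proposition}

\proof Let $\xi$ be a covector at $X=\Phi(U)$, with $a,b,a',b'$ as in (\ref{pi}), and
let $v=\pi^\sharp\xi$. Decompose
$$
\Ad_{(n,m)}^{-1}(a,b)=(\nu,\mu)+(A,E),\qquad
\Ad_{(m',n')}^{-1}(a',b')=(\mu',\nu')+(E',A'),
$$
where $(\nu,\mu)\in\fl_-$, $(A,E)\in\Lambda\oplus\fl_+$, $(\mu',\nu')\in\fl'_+$ and
$(E',A')\in\Lambda'\oplus\fl'_-$. The subscript $0$ will denote components in $\ft$.
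Put
$$
z=\Ad_u(E-E_0)\in\Ad_U\fn_-,\qquad z'=\Ad_{u'}(E'-E'_0)\in\Ad_U^{-1}\fn_+,
$$
\begin{align*}
\tilde a&=A-\Ad_Uz', & \tilde b&=\Ad_u(\mu+E_0)-\nu,\\
\tilde a'&=\Ad_{u'}(\mu'+E'_0)-\nu', & \tilde b'&=A'-\Ad_U^{-1}z .
\end{align*}
The pairs $(\tilde a,\tilde b)$ and $(\tilde a',\tilde b')$ lie in $\fb_+\times\fb_-$.
Their components in $\ft\times\ft$ are $(A_0,E_0)\in\Lambda$ and
$(E'_0,A'_0)\in\Lambda'$. The two expressions for $v$ in (\ref{pi}) give
$$
w:=n^{-1}vn'-\nu U+U\nu'=\tilde aU-U\tilde a'=\tilde bU-U\tilde b'.
$$
Therefore $w=\pi_0^\sharp\zeta$ with $\zeta=\tilde a-\tilde b$. It remains to show that
$d\Phi(w)=v$ and $\Phi^*\xi=\zeta$.

Along $w$, the flag $UB_-=u\dot w_0B_-$ moves by $\tilde b$. So
$\delta u=\tilde bu-uE_0=u\mu-\nu u$. Since $(\nu,\mu)\in\fl_-$, this means that
$\delta n=n\nu$ and $\delta m=m\mu$. In the same way $\delta n'=n'\nu'$. Hence
$d\Phi(w)=n(\nu U+w-U\nu')n'^{-1}=v$.

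Now take any tangent vector $eU$, $e\in\g$. Let it induce $\delta n=n\nu_1$,
$\delta m=m\mu_1$, $\delta n'=n'\nu'_1$ and $\delta m'=m'\mu'_1$. Put
$\eta=\Ad_n^{-1}\xi$. Then
$$
\eta=A-\tilde b-z=\zeta-z+\Ad_Uz',\qquad \Ad_U^{-1}\eta=\tilde a'+z'-A'.
$$
The value of $\Phi^*\xi$ on $eU$ is $\langle\eta,\nu_1+e-\Ad_U\nu'_1\rangle$.
Subtracting $\langle\zeta,e\rangle$, we are left with
\begin{equation}\label{rest}
\bigl(\langle\eta,\nu_1\rangle-\langle z,e\rangle\bigr)
+\bigl(\langle z',\Ad_U^{-1}e\rangle-\langle\Ad_U^{-1}\eta,\nu'_1\rangle\bigr).
\end{equation}
We have $e\equiv\Ad_u\mu_1-\nu_1$ modulo $\Ad_U\fb_-$, which is orthogonal to $z$. So
$\langle z,e\rangle=\langle E,\mu_1\rangle-\langle z,\nu_1\rangle$. Also
$\langle\eta,\nu_1\rangle=\langle A,\nu_1\rangle-\langle z,\nu_1\rangle$. Thus the
first bracket in (\ref{rest}) equals $\langle A,\nu_1\rangle-\langle E,\mu_1\rangle$,
which vanishes because $\fl$ is isotropic. Similarly
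$-\Ad_U^{-1}e\equiv\Ad_{u'}\mu'_1-\nu'_1$ modulo $\Ad_U^{-1}\fb_+$. So the second
bracket equals $\langle A',\nu'_1\rangle-\langle E',\mu'_1\rangle=0$. \qed

\begin{proposition}\label{open}
Suppose that $\UUU=\emptyset$. Then $\Phi$ is an open embedding, and the Hamiltonian
fields of $\pi_0$ together with $\h$ span all tangent spaces of $C$.
\end{proposition}

\proof For $x\in N_\pm$, let $\supp x$ be the smallest $J$ with $x\in M_J$.
Equivalently, it is the smallest $J$ with $x\in P_J^\mp$.

Suppose that $\Phi(U_1)=\Phi(U_2)=X$. Put $(n,m)=(n_2^{-1}n_1,m_2^{-1}m_1)\in L_-$, and
define $(m',n')\in L'_+$ in the same way. Since $Xn'_i\in m_i\dot w_0B_-$, we have
$n'\in B_-\dot w_0^{-1}m\dot w_0B_-$. This and the symmetric relation for $X^{-1}$ give
$$
\supp n'=(\supp m)^*\supset(\gamma\supp n)^*,\qquad
\supp n=(\supp m')^*\supset(\gamma'^{-1}\supp n')^*.
$$
So $\tau$ is defined on $\supp n$ and maps it into itself. Hence $\supp n\subset\UUU$ is
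empty, and then so is $\supp n'$. Thus $n=n'=1$ and $U_1=U_2$. An injective morphism
between smooth connected complex varieties of the same dimension is an open embedding.

Now let $\zeta=a-b=\Ad_U(a'-b')$ be a covector that annihilates $\h$ and satisfies
$\pi_0^\sharp\zeta=0$. Then $a=\Ad_Ua'$ lies in the Cartan subalgebra
$\fb_+\cap\Ad_U\fb_+$. So $a$ is determined by $a_0$, and $a_0=w_0a'_0$. The same holds
for $b$. Orthogonality to $\h$ means that $(a_0,b_0)\in\fq^\perp$ and
$(a'_0,b'_0)\in\fq'^\perp$. In other words, $a_0$ and $a'_0$ lie in the spans of
$\Gamma_1$ and $\Gamma'_1$, with $b_0=\gamma a_0$ and $b'_0=\gamma'a'_0$. These equations
give $\tau a_0=a_0$. The simple roots occurring in $a_0$ therefore lie in $\UUU$. So
$a_0=b_0=0$ and $\zeta=0$. \qed

\note Let $G=SL_3$, let $\gamma\alpha_1=\alpha_2$, and let $\Gamma'$ be trivial. Then
$\Phi$ adds to the second row the first row multiplied by the ratio of minors
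$\Delta_{13,23}/\Delta_{12,23}$. The minor $\Delta_{12,23}$, frozen in the standard
structure, becomes mutable. The frozen variables are $X_{13}$, $X_{31}$ and
$\Delta_{23,12}\Delta_{12,23}-\Delta_{13,12}\Delta_{13,23}$.

\section{Double cosets}\label{cosets}

By (\ref{pi}), the Hamiltonian fields are tangent to the double cosets of $Q$ and $Q'$ in
$G\times G$. Such cosets were used to classify symplectic leaves in \cite{Ya, LY}. We need
two facts about them.

Fix $X_0\in G$, put $d=(X_0,X_0)$, and let
$$
\SSS=\{(\ell,\ell')\in Q\times Q'\mid\ell d\ell'^{-1}\in G_{diag}\}.
$$
Define $q:\SSS\to G$ by $\ell d\ell'^{-1}=(X,X)$, $X=q(\ell,\ell')$. The variety $\SSS$ is
smooth, because $\fq'+\g_{diag}=\g\times\g$. In the right trivialization, its tangent
vectors are the pairs
\begin{equation}\label{tang}
\bigl((a+x,\,b+x),\ (a'+x',\,b'+x')\bigr),\qquad x\in\h_\Gamma,\ x'\in\h_{\Gamma'},
\end{equation}
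where $a,b,a',b'$ come from a covector $\xi$ as in (\ref{pi}). The map $q$ sends this vector
to $\pi^\sharp\xi+xX-Xx'$.

Let $G\times G$ act on $G$ by $g\cdot(g_1,g_2)=g_1^{-1}gg_2$. Define $p:\SSS\to G$ by
$$p(\ell,\ell')=1\cdot\ell=1\cdot\ell'd^{-1}.$$

\begin{lemma}\label{bundle}
{\rm 1)} The map $p$ is a principal $\tilde H$-bundle over a Zariski open set $Y\subset G$.
If $\varphi$ is the equation of a divisor contained in $G\setminus Y$, then $\varphi\circ p$
is a constant multiple of a character of $Q\times Q'$.

{\rm 2)} An $\tilde H$-stable Poisson divisor that does not contain $X_0$ is disjoint from
$q(\SSS)$.
\end{lemma}

\proof The image $Y$ of $p$ is the intersection of the open orbits $1\cdot Q$ and
$1\cdot Q'd^{-1}$. The fibres are the orbits of $\tilde H$ acting by left multiplication.
An irreducible divisor outside $Y$ is stable under one of the connected groups $Q$ and
$dQ'd^{-1}$, so its equation is a semi-invariant of that group. This proves 1).

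The fields $\pi^\sharp\xi+xX-Xx'$ are tangent to the divisor in 2). So its preimage under
$q$ is an $\tilde H$-stable union of connected components of $\SSS$. Since $Y$ is connected,
$\tilde H$ permutes these components transitively, and the preimage is empty. \qed

\begin{proposition}\label{normal}
Suppose that $q(\SSS)$ is dense in $G$. Let $f\in\OO(G)$ be an $\tilde H$-semi-invariant with
$f(X_0)\ne0$ whose divisor is Poisson. Then the vector field $\{\log f,\cdot\}$ lies in $\h$.
\end{proposition}

\proof The function $f\circ q$ has no zeros. Since $(\h_\Gamma)_{diag}\cap\fq^\perp=0$, and
likewise for $\Gamma'$, some power of the $\tilde H$-weight of $f$ extends to a character of
$Q\times Q'$. So a power of $f\circ q$, divided by a character, descends to a unit on $Y$. By
Lemma \ref{bundle}, that power of $f\circ q$ is itself a constant multiple of a character.

Hence the derivative of $\log f$ along $\pi^\sharp\xi$ is $\chi(a,b)+\chi'(a',b')$, where
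$\chi$ and $\chi'$ are linear forms on $\fl/\fq^\perp$ and $\fl'/\fq'^\perp$. The dual of
$\fl/\fq^\perp$ is $\fq\cap\g_{diag}$. So $\chi(a,b)=\langle x,\xi\rangle$ for some
$x\in\h_\Gamma$, and similarly $\chi'(a',b')=\langle x',\Ad_X^{-1}\xi\rangle$ for some
$x'\in\h_{\Gamma'}$. The field in question is therefore $\pm(xX+Xx')$. \qed

The second fact is an instance of the principle that a Poisson vector field cannot change
the periods of the symplectic leaves (cf. \cite{CF}).

\begin{proposition}\label{period}
Let $V$ be an $\tilde H$-invariant rational Poisson vector field on $G$. Suppose that its
polar divisor is Poisson and does not contain $X_0$. Let $S$ be a torus in the stabilizer of
$d$ in $Q^0\times Q'^0$. Then $V(X_0)$ is annihilated by the covector $a-b$ for every element
$((a,b),(a',b'))$ of the Lie algebra of $S$.
\end{proposition}

\proof By Lemma \ref{bundle}, $V$ is regular along $q(\SSS)$. Let $\beta$ be the $1$-form on
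$\SSS$ whose value on the vector (\ref{tang}) is $\langle\xi,V(X)X^{-1}\rangle$.

We claim that $\beta$ is closed. Consider the vector fields (\ref{tang}) with $x'=0$ and with
constant first component in $\fq$. They have the commutation relations of right-invariant
fields on $Q$. They commute with the generators of $H_{\Gamma'}$, and together with these they
frame $\SSS$. By (\ref{pi}), the Koszul bracket of right-invariant $1$-forms on $G$ is
right-invariant, and it is given by the bracket of $\fl$ with the same sign as for
right-invariant fields. So on two fields coming from $\fl$, the equation $d\beta=0$ says that
$V$ is a $1$-cocycle of the cotangent Lie algebroid. This holds because $V$ is Poisson. On the
other pairs of fields, the equation expresses the $H$-invariance of $V$.

The form $\beta$ is $\tilde H$-invariant and vanishes along the fibres of $p$. So it descends to
a closed form on $Y$.

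Now $S\subset\SSS$, and a cocharacter $\sigma$ of $S$ defines a loop in $Y$. By Lemma
\ref{bundle}, the equations of all divisors outside $Y$ are constant on this loop, since
characters are trivial on $Q^0\times Q'^0$. As $G$ is simply connected, the winding numbers
around these divisors detect $H_1(Y,\CC)$. So the integral of $\beta$ over the loop is zero.
On the other hand, $q$ equals $X_0$ on $S$. So this integral is $2\pi i$ times the value on
$V(X_0)$ of the covector given by $d\sigma$. The cocharacters span the Lie algebra of $S$.
\qed

\section{Proof of Theorem \ref{yes}}\label{pfyes}

We recall the standard seed on $C$ \cite[\S2]{BFZ}. Let $r=|\Pi|$, and let $\omega_\alpha$ be the
fundamental weights. A double reduced word for $(w_0,w_0)$ gives $N$ generalized minors
$z_1,\dots,z_N$, which are irreducible in $\OO(G)$. They include the $2r$ frozen minors
$\Delta_{\omega_\alpha,w_0\omega_\alpha}$ and $\Delta_{w_0\omega_\alpha,\omega_\alpha}$, whose zero
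sets make up $G\setminus C$. We choose a word in which the two reduced words for $w_0$ are not
interleaved, in the order for which the principal minors $\Delta_{\omega_\alpha,\omega_\alpha}$ occur
among the $z_i$. The following facts are known.
\begin{itemize}
\item[(a)] The $z_i$ are coordinates on an open torus $\TT_0\subset C$. Each adjacent seed also gives
an open torus, which meets the zero set of the exchanged minor \cite[Lemma 2.12]{BFZ}.
\item[(b)] The $N-2r$ monomials $y_i$ of this seed are $T\times T$-invariant and independent
\cite[\S2]{BFZ}. So they span the invariant monomials over $\mathbb Q$.
\item[(c)] The $z_i$ are log-canonical for the standard structure \cite[\S4.3]{book}. Being
$T\times T$-homogeneous, they are log-canonical for $\pi_0$ as well.
\end{itemize}
The graph of this seed is connected. Indeed, consecutive mutable vertices attached to one simple root
are adjacent. For neighbouring roots $i$ and $j$, a reduced word for $w_0$ contains a subword $iji$ or
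$jij$, and this gives an edge between mutable vertices attached to $i$ and $j$.

We identify $C$ with its image under $\Phi$. By Propositions \ref{poissonmap} and \ref{open}, we may
apply Proposition \ref{seed} to $Z=G$ and $\TT=\Phi(\TT_0)$. We obtain a seed of full rank for which 2)
holds. Changing $\fl$ and $\fl'$ changes $\Omega$ by an element of $\wedge^2\h$. This does not affect
(\ref{comp}), because $b_k\in\mathcal Y$. So 4) holds.

\medskip
{\it The frozen variables.} Take $X_0\in\TT$. Then $q(\SSS)$ is dense by Proposition \ref{open}. The
torus $\TT$ is $\tilde H$-stable and $\tilde H$ acts on it by translations, so the $x_j$ are
$\tilde H$-semi-invariants. By Proposition \ref{normal}, $\Omega(e_j,\mathcal Y)=0$ for frozen $j$. Now
(\ref{inj}) shows that the rank $N-\dim H$ of $\mathcal Y$ is at most the number of mutable indices. The
$b_k$ are independent elements of $\mathcal Y$, so they span it over $\mathbb Q$. This proves 3) and the
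count of frozen variables in 1).

\medskip
{\it The graph is connected.} Call an index {\it old} if its divisor meets $C$. By (a), old indices are
mutable, and their monomials $y_i^{\pm1}$ are those of the standard seed. Since
$b_{ji}=\ord_{D_j}y_i$, the old indices span the standard graph, which is connected. Suppose that some
other mutable index $k$ is adjacent to no old index. We shall reach a contradiction.

Say that a function on $C$ has weight $(\lambda,\mu)$ if $f(tUt')=\lambda(t)\mu(t')f(U)$. The monomial
$y_k$ has no zeros or poles on $C$, so it is a monomial in the frozen minors. Its weight is therefore of
the form $(\mu,w_0\mu)$. Here $\mu\ne0$ by (b), because $y_k$ is independent of the old $y_i$.

The old $y_i$ do not involve $x_k$. By (b) again, there are $A,A'\in\ft$ such that a Laurent monomial of
weight $(\lambda,\lambda')$ has degree $\lambda(A)+\lambda'(A')$ in $x_k$. The map $\Phi$ preserves the
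principal minors, so they are among the old $x_i$, up to scalars. Hence $A'=-A$.

For $x\in N_-$ and $\alpha\in\Pi$, let $x_\alpha$ be the coefficient of $e_{-\alpha}$ in $\log x$. Put
$F_\alpha(X)=(X_-)_\alpha$, where $X=X_-X_0X_+$ is the Gauss decomposition. This function is regular where
the principal minors do not vanish. In particular, it is regular on $\TT$ and along $D_k$. The relations
$m=nu$ and $m_{\gamma\alpha}=n_\alpha$ for $\alpha\in\Gamma_1$, with $n_\alpha=0$ otherwise, give
$$
F_\alpha(\Phi(U))=F_\alpha(U)+n_\alpha=F_\alpha(U)+u_{\gamma\alpha}+u_{\gamma^2\alpha}+\cdots .
$$
The summands on the right are nonzero Laurent polynomials of distinct weights $(-\gamma^j\alpha,0)$,
$j\ge0$.

Suppose that $\alpha(A)>0$. Then the coefficient of $x_k^{-\alpha(A)}$ in this sum is nonzero, and by
(\ref{val}) it is divisible by $1+y_k$. So it contains two monomials whose ratio is a nontrivial power of
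$y_k$. This is impossible, since the second components of all the weights are zero and $w_0\mu\ne0$. Hence
$\alpha(A)\le0$ for all $\alpha\in\Pi$.

The same argument applies to $X_+=U_+n'^{-1}$, where the weights have the form $(0,-\beta)$ with $\beta\in\Pi$.
It gives $\alpha(A')\le0$ for all $\alpha$. So $A=A'=0$, although $x_k$ has degree one. This contradiction
completes the proof of 1).

\medskip
{\it Compatible structures.} The structures $c\pi+s$ satisfy (\ref{comp}). Conversely, let $\Omega'$ satisfy
(\ref{comp}) with constants $d'_k$. Then $d'_jb_{jk}=-d'_kb_{kj}$, so $d'_k/d_k$ is a constant $c$ on the
connected graph. The form $\Omega'-c\Omega$ annihilates $\mathcal Y$, so it is given by some $s\in\wedge^2\h$.

Finally, let $\fl=\fl'$, and suppose that $c\pi+s$ is a Poisson-Lie structure. Then $s=\rho^R-\rho^L$ for some
$\rho\in\wedge^2\g$. Average this equality over right translations by a maximal compact subgroup of $G$. Neither
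$\g$ nor $\wedge^2\g$ contains invariants. So $\rho^R$ equals the $\wedge^2\h_\Gamma$-component of $s$ formed by
right-invariant fields, and $\rho\in\wedge^2\h_\Gamma$. Conversely, every such $\rho$ gives a Poisson-Lie
structure. This proves 5). \qed

\section{Proof of Theorem \ref{no}}\label{pfno}

\begin{lemma}\label{casimir}
Suppose that $\UUU\ne\emptyset$. For generic $d\in G\times G$, the identity component of the stabilizer of $d$ in
$Q^0\times Q'^0$ is a torus. Moreover, $G\times G$ has a nonconstant $Q\times Q'$-invariant rational function.
\end{lemma}

\proof The subspace $\fs_d=\fq^\perp\cap\Ad_d\fq'^\perp$ is isomorphic to the Lie algebra of this stabilizer. It is
also the orthogonal complement of the tangent space of the double coset $QdQ'$.

Take $d=(\dot w_0t_1,\dot w_0t_2)$ with $t_1,t_2\in T$. Then $\fs_d$ is the sum of its intersections with
$\ft\times\ft$, $\fn_+\times\fn_+$ and $\fn_-\times\fn_-$. The first of these contains the nonzero element
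$(x,\gamma x)$, where $x=\sum_{\alpha\in\UUU}\alpha$.

Let $(a,b)$ lie in the second, and suppose that a root $\beta$ occurs in $a$. Then $\beta^*$ is in the span of
$\Gamma'_1$, the root $(\gamma'\beta^*)^*$ occurs in $b$, and $\tau^{-1}\beta$ occurs in $a$. The coefficients of $a$ at
$\tau^{-1}\beta$ and at $\beta$ differ by a fixed constant times $\beta^*(t_1)(\gamma'\beta^*)(t_2)^{-1}$. So the roots
occurring in $a$ form cycles, and each cycle forces a nontrivial character of $T\times T$ to take a fixed value at
$(t_1,t_2)$. For generic $(t_1,t_2)$ we get $a=0$, and hence $b=0$. The third intersection is treated in the same way.

Thus $0\ne\fs_d\subset\ft\times\ft$ for generic $(t_1,t_2)$. The inclusion shows that $\dot w_0T\times\dot w_0T$ is
transversal to $QdQ'$ at $d$. So the double cosets of these points fill a dense open subset of $G\times G$. They have
positive codimension, and Rosenlicht's theorem provides the invariant function. \qed

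The set $QG_{diag}$ is open. Therefore the first assertion of the lemma holds at $(X_0,X_0)$ for generic $X_0\in G$,
and the invariant function restricts to a nonconstant rational function $c$ on $G=G_{diag}$. The function $c$ is an
$\tilde H$-invariant Casimir function.

Suppose now that a cluster structure as in Theorem \ref{no} exists. Take one of its seeds. No $b_k$ is zero, since
otherwise $x_k$ would be a unit of $\OO(G)$. Inverting the $x_j$ in $\OO(G)$ gives the ring of Laurent polynomials,
so each seed defines an open torus in $G$. A Laurent monomial that is regular on $G$ has nonnegative exponents: for a
mutable $k$ this follows by mutating at $k$, and for a frozen $k$ it holds by definition. So the $x_j$ are irreducible
and define distinct divisors $D_j$. The same applies to the adjacent seeds. Hence the generic point of a mutable $D_k$
lies in the torus of the seed mutated at $k$.

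Let $I$ be the set of mutable $k$ with $d_k\ne0$ in (\ref{comp}). For $j\notin I$, the field $\{\log x_j,\cdot\}$
annihilates all $y_k$. So it belongs to the global toric action and preserves $\OO(G)$. Hence $D_j$ is Poisson for
$j\notin I$.

Consider the fields $V=\sum_j v_jx_j\,\partial/\partial x_j$, $v_j\in\CC$, that annihilate $y_k$ for all $k\in I$. They
are Poisson, and they are $H$-invariant because the $x_j$ are homogeneous. They are regular along $D_k$ for $k\in I$,
so their polar divisors are Poisson.

By (\ref{comp}), the span of the $b_k$, $k\in I$, meets $\ker\Omega$ trivially. So these fields, together with the
Hamiltonian ones, span the tangent spaces of the torus. Since $c$ is a nonconstant Casimir function, we can choose $V$
with $V(c)\ne0$.

The function $V(c)$ is again an $H$-invariant Casimir function. So $V/V(c)$ is an $H$-invariant Poisson field whose
polar divisor is Poisson. Averaging it over the finite group $\tilde H/H$, we get a field $V_1$ that satisfies the
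assumptions of Proposition \ref{period} at a generic point $X_0$, and for which $V_1(c)=1$.

The covector $dc(X_0)$ lies in the kernel of $\pi$ and annihilates $\h$. By (\ref{pi}), it equals $a-b$ with
$(a,b)\in\fq^\perp$, $(a',b')\in\fq'^\perp$ and $(a,b)=\Ad_{(X_0,X_0)}(a',b')$. This is an element of the Lie algebra
of the torus from Lemma \ref{casimir}. So Proposition \ref{period} gives $V_1(c)(X_0)=0$, a contradiction. \qed

\end{document}
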